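\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tA}{\tilde A}
\newcommand{\Zc}{Z_{coh}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Pythagoras numbers of real surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Ru} J.\,M. Ruiz began the classification of the real analytic surface
germs with Pythagoras number $2$, the smallest possible value. (The Pythagoras
number $p(A)$ of a ring $A$ is the least $p$ such that every sum of squares in
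$A$ is a sum of $p$ squares.) J.\,F. Fernando \cite{F2,F3} completed the
classification in embedding dimension three. He also proved that there are no
further complete intersections, and he found three families of examples in
higher embedding dimension; see \cite{F4} for an overview. The corresponding
problem for curve germs is solved in \cite{CR}. For surfaces of arbitrary
embedding dimension it has, as far as we know, remained open even in the normal
case.

We solve it for all Cohen--Macaulay germs (Theorem \ref{main}). A normal germ
has Pythagoras number $2$ if and only if it is a {\em rational} singularity and
all the exceptional curves of its minimal resolution are real projective lines.
The non-normal ones are obtained from these by gluing along real curves,
subject to one linear condition. In all these cases every positive semidefinite
element is a sum of two squares. Without the Cohen--Macaulay assumption this
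last implication fails, and we do not classify such germs.

In general the Pythagoras number of a surface germ can be arbitrarily large
\cite{FR}, and the known upper bounds \cite{F1,FRS} grow with the multiplicity.
In section 3 we show that for a normal germ the multiplicity can be replaced by
the geometric genus:
$$p(A)\leq 2p_g+4.$$
For this we solve the equation in the sections of a line bundle over a suitable
exceptional cycle, and then lift the solution. Sections 4 and 5 contain the
classification.

Finally, we compute the Pythagoras number of every real rational surface
singularity. It is either $2$ or $4$ (Theorem \ref{rat}), so the above bound is
attained for $p_g=0$. The value $3$ occurs for $p_g=1$.

\section{Preliminaries}

\subsection{}\label{conv}
By a {\em singularity} we mean a two-dimensional complete noetherian local
$\R$-algebra $(A,\m)$ with residue field $\R$. (In the induction of section 3
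the residue field $\C$ is allowed as well.) A ring is {\em real} if it is
reduced and the residue fields of its minimal primes are formally real. An
element is {\em positive semidefinite} (psd) if it is non-negative in every
ordering of the residue field of every prime. The subscript $\C$ denotes
complexification, and a bar denotes complex conjugation.

\subsection{Approximation.}\label{appr}
A complete noetherian local ring has the strong approximation property
\cite{PP}: for any system of polynomial equations and any $c$ there is an $n$
such that every solution modulo $\m^n$ is congruent modulo $\m^c$ to an exact
solution. In particular, the sums of $k$ squares form an $\m$-adically closed
set. Together with Artin's theorem \cite{Ar68}, this shows that the ring of a
real analytic germ and its completion have the same Pythagoras number. Hence
nothing is lost by working with complete rings.

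\subsection{Resolutions.}\label{res}
Let $A$ be normal. A resolution $X\to\Spec A$ is {\em good} if its reduced
closed fibre $E$ is a normal crossing divisor whose irreducible components (as
$\R$-schemes) are regular. A {\em cycle} is a divisor supported on $E$. We set
$p_g=\dim_\R H^1(X,\cO_X)$, and $A$ is {\em rational} if $p_g=0$.

Since $A$ is complete, a union of some, but not all, of the components of $E$
can be contracted, by a multiple of a divisor meeting exactly the other
components. Each contracted connected curve $C$ gives a complete normal local
ring $A'$. By base change it has a resolution $X'\to\Spec A'$ with exceptional
curve $C$, and $X$ and $X'$ have the same completion along $C$.

\subsection{Real divisors.}\label{realdiv}
A prime divisor, or its valuation $v$, is {\em real} if its function field is
formally real. In this case a nonzero psd element has even value, and
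\begin{equation}\label{val}
v\big(\textstyle\sum h_j^2\big)=2\min_j v(h_j).
\end{equation}
A component of $E$ is real if and only if it has a real point, and then it has
infinitely many. A non-exceptional prime divisor has function field $\R((t))$
or $\C((t))$. In the second case it is non-real and splits over $\C$ into two
conjugate divisors.

If $A$ is real, then $E$ has a real component. Indeed, the convex hull of $\R$
in an ordering of the fraction field is a valuation ring dominating $A$, and
its centre on $X$ is a real point. Since the function field of a real curve is
not pythagorean, $p(A)\geq 2$ for every real singularity.

A good resolution is {\em split} if all the components of $E$ are isomorphic to
$\bP^1_\R$ and all the nodes of $E$ are real. This property is preserved by
blowing up real points. We call $A$ split if it has a split resolution. For
rational $A$ the curve $E_\C$ is a tree of projective lines. Hence a rational
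$A$ is split if and only if all the exceptional curves of its minimal
resolution are real. Regular rings count as split and rational.

\subsection{The cohomological cycle.}\label{coh}
By a {\em form} we mean a section of $\omega_X$ with arbitrary poles along $E$.
Since $H^1(X,\omega_X)=0$ \cite{Li78}, for every cycle $Z>0$ the space
$H^1(\cO_Z)$ is dual to
$$H^0(\omega_Z)=H^0(\omega_X(Z))/H^0(\omega_X).$$
Let $\Zc\geq 0$ be the smallest cycle bounding the poles of all forms
(cf.\ \cite{Reid}, Chapter 4). Then $h^1(\cO_Z)\leq p_g$, with equality if and
only if $Z\geq \Zc$.

\subsection{Line bundles.}\label{lip}
We will use the following theorem of Lipman (\cite{Li69}, 12.1; for the
vanishing on rational singularities see also \cite{Ne}, section 4).

{\em Let $Y$ be proper over a local ring, with fibres of dimension $\leq 1$ and
$H^1(Y,\cO_Y)=0$. A line bundle of degree zero on every curve of the closed
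fibre is trivial. If $\cL$ is nef, i.e.\ has non-negative degree on these
curves, then $\cL$ is globally generated and $H^1(Y,\cL)=0$.}

In the latter case $H^1(Z,\cL|_Z)=0$ for every closed subscheme $Z$ as well. We
also recall that on a resolution of a complex rational singularity
$\chi(Z)=-Z\cdot(Z+K)/2\geq 1$ for every cycle $Z>0$, with equality for the
fundamental cycle of a connected subcurve \cite{Ar66}.

\section{Sums of squares on the resolution}

\subsection{}\label{pres}
In this section $A$ is normal, with residue field $\R$ or $\C$. Let $X$ be a
good resolution, $\cL\subset\cO_X$ an invertible ideal, and
$f\in H^0(X,\cL^2)$. A {\em $k$-presentation} of $f$ on a closed subscheme $Z$
is a vector $h\in H^0(Z,\cL)^k$ whose entries generate $\cL|_Z$ and which
satisfies $h\cdot h:=\sum h_j^2=f|_Z$.

\subsection{Lemma.}\label{lift}
{\em Let $Z$ be a cycle with $Z\geq E$ and $Z\geq\Zc$. If $f$ has a
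$k$-presentation on $Z$, then it has one on $X$.}

\begin{proof}
First we pass from $Z$ to $Z'=Z+E_i$, where $E_i$ is a component of $E$. The
kernel $\cJ$ of $\cO_{Z'}\to\cO_Z$ is annihilated by the ideal of $E$. Let $h$
be a presentation on $Z$, and let $\cT$ be the kernel of the surjection
$\cL|_Z^{\oplus k}\to\cL^2|_Z$, $u\mapsto h\cdot u$. Because this map is
surjective, $h$ lifts to presentations $h_\alpha$ on the members of an affine
cover of $Z'$. The differences $h_\alpha-h_\beta$ define a class
$o\in H^1(\cT\otimes\cJ)$.

By the exactness of the Koszul complex, $\cT$ is generated by the sections
$Mh$, where $M$ is a real skew-symmetric matrix. Since $Z$ is a curve, $o$ is a
sum of classes $\xi Mh$ with $\xi\in H^1(\cJ)$. By \ref{coh} we have
$h^1(\cO_Z)=h^1(\cO_{Z'})$, so the connecting map
$\delta:H^0(\cO_Z)\to H^1(\cJ)$ is onto. Constants lift to $Z'$, so we can write
$$-o=\textstyle\sum_l\delta(\theta_l)M_lh$$
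with nilpotent $\theta_l\in H^0(\cO_Z)$. Choose local lifts $\theta_{l,\alpha}$
and consider the orthogonal matrices
$\Theta_\alpha=\prod_l\exp(\theta_{l,\alpha}M_l)$. Nilpotents annihilate $\cJ$,
hence
$$\Theta_\alpha h_\alpha-\Theta_\beta h_\beta=h_\alpha-h_\beta+
\textstyle\sum_l(\theta_{l,\alpha}-\theta_{l,\beta})M_lh .$$
This is a coboundary $u_\alpha-u_\beta$ in $\cT\otimes\cJ$, and the vectors
$\Theta_\alpha h_\alpha-u_\alpha$ glue to a presentation on $Z'$.

Thus $f$ has a $k$-presentation on $nE$ for every $n$. By the theorem on formal
functions, $H^0(X,\cL)$ and $H^0(n'E,\cL)$ have the same image in $H^0(nE,\cL)$
for $n'\gg n$. Hence there are vectors $h\in H^0(X,\cL)^k$ generating $\cL$ for
which $h\cdot h-f$ lies in an arbitrarily high power of $\m$. Express their
entries in fixed generators of the $A$-module $H^0(X,\cL)$ and apply \ref{appr}
to the coefficients. We get an exact solution congruent to one of these vectors
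modulo $\m H^0(X,\cL)$, and it still generates $\cL$.
\end{proof}

The next lemma treats one component of $E$. As in \cite{CDLR,F1}, a finite
projection reduces the question to matrices.

\subsection{Lemma.}\label{curve}
{\em Let $C$ be a connected regular projective curve over $\R$, and set
$q=\dim_\R H^1(\cO_C)$. If $g_1,\ldots,g_N$ generate a line bundle $\cL$, then
$\sum g_i^2$ is a sum of $2q+4$ squares of sections which generate $\cL$.}

\begin{proof}
Assume first that $C$ is geometrically connected. It has an effective divisor
of degree $q+1$ or $q+2$, hence a finite map $\varphi:C\to\bP^1_\R$ of degree
$\leq q+2$. The $g_i$ generate a subsheaf $\cE\cong\oplus_{a=1}^r\cO(d_a)$ of
$\varphi_*\cL$, where $r\leq q+2$. Then $F=\sum g_i\otimes g_i$ is a symmetric
matrix of binary forms of degrees $d_a+d_b$, positive definite at every real
point. By the matrix Fej\'er--Riesz theorem \cite{Ya}, $F=G\bar G^{t}$ for a
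complex $r\times r$ matrix $G$ whose $a$-th row consists of forms of degree
$d_a$, and whose determinant vanishes only in the open upper half-plane. The
real and imaginary parts of the columns of $G$ are $2r$ sections of $\cE$ whose
squares add up to $F$. They generate $\cE$, since at each point $G$ or $\bar G$
is invertible. Hence they generate $\cL$.

Otherwise $C$ is a complex curve of genus $q/2$. Choose two sections $a,b$
generating $\cL$. By the sequence
\begin{equation}\label{kosz}
0\to\cO\to\cL\oplus\cL\stackrel{(a,b)}{\longrightarrow}\cL^2\to 0,
\end{equation}
the subspace $aH^0(\cL)+bH^0(\cL)$ of $H^0(\cL^2)$ has complex codimension
$\leq q/2$. So $\sum g_i^2=au+bv+\sum c_ig_i^2$, with at most $q/2$ nonzero
constants $c_i\in\C$. It remains to write
$au=(\frac{a+u}{2})^2+(i\frac{a-u}{2})^2$, and similarly for $bv$.
\end{proof}

\subsection{Theorem.}\label{bound}
{\em Let $A$ be a normal singularity.

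(a) $p(A)\leq 2p_g+4$.

(b) If $A$ is split, then $p(A)\leq p_g+2$.}

\begin{proof}
Let $f=\sum_{i=1}^Ng_i^2$, where $I=(g_1,\ldots,g_N)\neq 0$.

(a) Set $k=2p_g+4$. We prove by induction on $p_g$, for both residue fields,
that {\em $f=\sum_{j=1}^kh_j^2$, where $(h_1,\ldots,h_k)$ has the same integral
closure as $I$}. Take a good resolution on which $\cL=I\cO_X$ is invertible. By
\ref{lift} it is enough to find a $k$-presentation on one cycle $Z$ with
$Z\geq E$ and $Z\geq\Zc$. There are two cases.

\vspace{1mm}
\noindent (I). {\em Some form generates $\omega_X(\Zc)$ at a singular point $x$
of $\Zc$.} This includes the case of non-reduced $\Zc$. Blow up $x$. The new
curve has multiplicity ${\rm mult}_x\Zc-1\geq 1$ in the new cohomological
cycle. If this exceeds $1$, blow up a general point of the new curve, and so
on. We arrive at a resolution, still called $X$, with a component
$F\cong\bP^1_\kappa$ ($\kappa=\R$ or $\C$) such that $F$ has multiplicity one in
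$\Zc$ and $\cL|_F$ is trivial.

The $g_i|_F$ can be regarded as constants in $\kappa$. Set $d=[\kappa:\R]$.
After a real orthogonal substitution, $g_i|_F=0$ for $i>d$, and then
$g_1,\ldots,g_d$ generate $\cL$ along $F$. Put $f'=\sum_{i>d}g_i^2$ and
$C=E-F$.

Contract a connected component of $C$ as in \ref{res}. By \ref{coh} the
resulting ring $A'$ has smaller geometric genus than $A$. By induction,
$f'=\sum_{j=1}^{k-2}h_j'^{\,2}$ in $A'$, where the $h'_j$ and the $g_i$ $(i>d)$
generate ideals with the same integral closure. (If these $g_i$ vanish, take
$h'_j=0$.) So the $h'_j$ are sections of $\cL(-F)$ on $X'$, and they generate
$\cL$ wherever the $g_i$ $(i>d)$ do.

Do this for every connected component of $C$, and put $Z=F+nC$. By the sequence
$$0\to\cL(-F)|_{nC}\to\cL|_Z\to\cL|_F\to 0$$
the $h'_j$ define sections of $\cL|_Z$ which vanish on $F$. Together with
$g_1,\ldots,g_d$ they form a presentation of $f$ on $Z$ with at most $k$
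entries. For large $n$ we have $Z\geq\Zc$.

\vspace{1mm}
\noindent (II). {\em There is no such point.} Then $\Zc\leq E$, and every
section of $\omega_E$ vanishes at every node of $E$. Hence the dual graph of
$E_\C$ has no loop, because a loop carries a differential with nonzero
residues. By \ref{curve}, $f$ has a $k$-presentation on each component of $E$.
We glue them.

If the residue field is $\R$, conjugation acts on the tree $E_\C$. It reverses
no edge, since the components of $E$ are regular. So it fixes a vertex, which
we take as the root. If the residue field is $\C$, take any component of $E$ as
the root. In both cases $E$ becomes a rooted tree, in which the field of
constants $\kappa$ of a non-root component equals the residue field of the node
joining it to its parent. At this node the two presentations give nonzero
vectors in $\kappa^k$ with the same sum of squares. By Witt's theorem they
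differ by an element of $O_k(\kappa)$. Modifying the presentations by these
matrices, starting from the root, we obtain a presentation on $Z=E$.

\vspace{1mm}
(b) We use the same induction, blowing up only real points. We may assume that
$I\subset\m$. By \ref{appr} we may add to $f$ squares from a high power $\m^n$.
Adding the squares of generators of $\m^n$, we make $I$ $\m$-primary. Then we
add $\lambda y^2$, where $y\in\m^n$ has no common component with $f$ and
$\lambda>0$ is general. By Bertini's theorem this makes the divisor of $f$ on
$\Spec A$ reduced.

Start with a split resolution and blow up the real base points of $I$. We get a
split $X$ and an ideal $\cL=\cO_X(-Z_I)\supset I\cO_X$, where $Z_I$ is a cycle,
such that the $g_i$ generate $\cL$ at all real points of $E$.

In case (II), $f$ is a positive definite binary form on each component. It
equals $\gamma\bar\gamma$, where $\gamma$ has all its zeros in the upper
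half-plane. This gives a $2$-presentation, and we glue and lift as before.

In case (I) all the centres can be chosen real, so $d=1$ and the rings $A'$ are
split. By induction $f'=\sum h_j'^{\,2}$ in $A'$, with $p_g+1$ terms. The
divisor $Z_I+F$ has only real components on $X'$, so by \eqref{val} the $h'_j$
are sections of $\cL(-F)$. Let $\fa\cL$ be the subsheaf generated on $X'$ by
$g_1$ and the $h'_j$. Then $f\in\fa^2\cL^2$. Hence the zero set of $\fa$
contains no real point of $E$. As the divisor of $f$ is reduced outside $E$, it
contains no curve either. So it is a finite subset of $C\setminus F$.

The ideals $\fa$ belonging to the various $A'$ therefore define an ideal $\fa$
on $X$. Blow up until it becomes invertible, and replace $\cL$ by $\fa\cL$.
This does not change the multiplicity of $F$ in $\Zc$. Now $g_1$ and the $h'_j$
form a $(p_g+2)$-presentation on $F+n(E-F)$ for every $n$, and \ref{lift}
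applies.
\end{proof}

\section{Blow-ups of rings with Pythagoras number two}

\subsection{}\label{convex}
In this section $A$ is a real Cohen--Macaulay singularity with $p(A)=2$. It may
be non-normal or reducible. Let $\tA$ be its normalization. By a good
resolution we mean the disjoint union of good resolutions of the local factors
of $\tA$.

Call an ideal $I$ {\em convex} if $I=\{g\in A: v_j(g)\geq n_j\mbox{ for all }j\}$
for a non-empty set of real exceptional curves of a good resolution, with
valuations $v_j$, and integers $n_j>0$. Such an ideal is $\m$-primary. By
\eqref{val}, $\sum h_j^2\in I^2$ implies $h_j\in I$. Hence {\em every sum of
squares of elements of $I$ is a sum of two squares of elements of $I$}.

The first step is a dimension count, which is standard in the projective case
(cf.\ \cite{BPSV}).

\subsection{Lemma.}\label{stable}
{\em Let $I$ be convex, and let $Y$ be its blow-up. Then $I^2=(a,b)I$ for some
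$a,b\in I$. Moreover, $H^1(Y,\cO_Y)=0$ and $H^0(Y,\cO_Y(1))=I$.}

\begin{proof}
Set $V_n=I^n/\m I^n$. The sums of squares of elements of $V_1$ form a convex
cone which spans $V_2$, and so has interior points. By \ref{convex} this cone
is the image of the map $(a,b)\mapsto a^2+b^2$. By Sard's theorem the
differential is onto at some point, that is, $aV_1+bV_1=V_2$. Nakayama's lemma
gives $I^2=(a,b)I$.

Therefore $(a:b)$ is a finite morphism $Y\to\bP^1_A$, and the direct image of
$\cO_Y$ is a quotient of $\cO\oplus\cO(-1)^{\oplus n}$ for some $n$. This gives
$H^1(Y,\cO_Y)=0$. Since $A$ has depth two, $H^0(Y,\cO_Y)=A$. A section of
$\cO_Y(1)=I\cO_Y$ is thus an element of $A$ satisfying the inequalities which
define $I$.
\end{proof}

\subsection{}\label{tree}
Let $G$ be the reduced closed fibre of $Y_\C$. It is connected, because
$H^0(Y,\cO_Y)=A$, and all its subcurves have $H^1(\cO)=0$. So its components
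are projective lines, and two connected subcurves without common component meet
in at most one point.

By \ref{realdiv}, $G$ has a real point. It follows that every conjugation
invariant component $G_1$ has one. Indeed, if the given point is not on $G_1$,
then the connected component of $\overline{G\setminus G_1}$ containing it is
invariant and meets $G_1$ in a single point.

\subsection{Proposition.}\label{rees}
{\em Let $I$ be convex, and let $X$ be a good resolution on which $\cL=I\cO_X$
is invertible. Then $X\to Y$ contracts every non-real exceptional curve.}

\begin{proof}
Assume that a non-real curve, with valuation $w$, is not contracted. Let $E'$
be one of its complex components, $G_1\subset G$ its image, and $d>0$ the
degree of $\cO_Y(1)$ on $G_1$. We construct a sum of squares which has a branch
too tangent to $E'$.

In the residue field of $w$ there is a relation $1+\sum z_i^2=0$. Lift it and,
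if necessary, replace $1$ by $(1+\pi)^2$, where $w(\pi)=1$. We get
$w(\sum(u_i/e)^2)=1$ for some $u_i,e\in A$. Choose $b\in I$ with $w(b)=w(I)$,
and set $\psi=\sum(be^{d-1}u_i)^2$. As a section of $\cL^2$, $\psi$ vanishes
along $E'$ to the order $k=1+2d\,w(e)$, which is prime to $2d$.

Choose a general point $y\in G_1$, real if $G_1$ is invariant (cf.\ \ref{tree}),
and a point $x\in E'$ above it. We may assume that $y$ is a smooth point of
$G$, that $E'\to G_1$ is \'etale at $x$, and that the divisor of $\psi$ near
$x$ is $kE'$. Let $c$ be a function on $Y_\C$ near $y$ which restricts to a
uniformizer of $G_1$; we take it real if $y$ is real. Since $A$ is complete,
$\Spec(\cO_{Y_\C,y}/c)$ is a Cartier divisor $D$ on $Y_\C$. It meets $G$ only
at $y$.

Put $D'=D$ if $G_1$ is invariant, and $D'=D+\bar D$ otherwise. The line bundle
$\cO_Y(1)(-dD')$ is real and nef, so it is globally generated by \ref{lip}. By
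\ref{stable} we obtain $a\in I$ whose local equation at $y$, as a section of
$\cO_Y(1)$, is $c^d$ times a unit.

Let $t$ be a local equation of $E'$, so that $(c,t)$ are coordinates at $x$.
The section $f=a^2+\psi$ of $\cL^2$ has the local equation
$$c^{2d}\cdot\mbox{unit}+t^k\cdot\mbox{unit},$$
which is irreducible. On the other hand, $f=\gamma\bar\gamma$ with
$\gamma\in I_\C$, by \ref{convex}. One of the two factors must then vanish on
$E'$ to the order exactly $2d$ at $x$. This factor comes from a section of a
line bundle of degree $d$ on $G_1$, a contradiction.
\end{proof}

\section{The main theorem}

\subsection{}\label{cond}
Let $A$ be a real Cohen--Macaulay singularity, and let $\fc$ be the conductor
of $A\subset\tA$. Since $\fc={\rm Hom}_A(\tA,A)$ has depth two, it is a
divisorial ideal of $\tA$. Hence the rings
$$R=A/\fc\ \subset\ S=\tA/\fc$$
are Cohen--Macaulay of dimension one, or zero if $A$ is normal. Let
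$K_R\subset K_S$ be their total rings of fractions, and $R^\nu\subset S^\nu$
their integral closures in $K_R$ and $K_S$.

\subsection{Theorem.}\label{main}
{\em For a real Cohen--Macaulay singularity $A$ the following are equivalent.

(a) $p(A)=2$.

(b) Every psd element of $A$ is a sum of two squares.

(c) The local factors of $\tA$ are rational and split, the ring $S$ is real,
and $S^\nu=S+R^\nu$.

\noindent In particular, a normal real singularity has Pythagoras number $2$ if
and only if it is rational and split.}

\begin{proof}
(b)$\Rightarrow$(a) is clear.

(c)$\Rightarrow$(b). Let $f$ be psd. First we extend to $\tA$ the usual
factorization argument for $\R[[x,y]]$. Take a split resolution of a local
factor of $\tA$ in which $f\neq 0$. By \ref{realdiv} the complexified divisor
of $f$ has the form $D+\bar D$. The exceptional curves are invariant, so $D$
and $\bar D$ have the same degree on each of them, and this degree is zero. By
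\ref{lip}, $D$ is the divisor of a function $\gamma$. The unit
$f/\gamma\bar\gamma$ is real and positive, hence a square. Thus we can write
$f=\gamma\bar\gamma$ with $\gamma\in\tA_\C$.

The rings $R^\nu$ and $S^\nu$ are products of copies of $\R[[t]]$. So $f=h^2$
in $R^\nu$, and $\gamma=he^{i\theta}$ in $S^\nu_\C$ for some $\theta\in S^\nu$.
Write $\theta=\alpha+\beta$, where $\alpha\in R^\nu$ and $\beta$ is the class
of an element of $\tA$, also denoted by $\beta$. The image of
$\gamma e^{-i\beta}$ in $S^\nu_\C$ is $he^{i\alpha}\in R^\nu_\C$. Therefore the
real and imaginary parts of $\gamma e^{-i\beta}$ lie in $A_\fp$ for every prime
$\fp$ of height one. Since $A$ has depth two, they lie in $A$. Their squares
add up to $f$.

(a)$\Rightarrow$(c). We proceed in four steps. On any normal modification of
$\Spec\tA$, let $\Delta$ denote the strict transform of the divisor $\Spec S$.
The sections of $\cO(-\Delta)$ form the ideal $\fc$, so they belong to $A$.

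\vspace{1mm}
\noindent (I). {\em Some convex ideals.} Let $X$ be any good resolution. Denote
by $E_j$ its real exceptional curves, by $v_j$ their valuations, and by $N$ the
union of the non-real ones. Choose a cycle $Z>0$ such that $\cO_X(-Z-\Delta)$
and all the $\cO_X(-Z-E_j-\Delta)$ are very ample. Let $I$, respectively $I_j$,
be the convex ideal defined by the coefficients of $Z$, respectively $Z+E_j$,
along the real curves. These ideals contain the sections of the corresponding
very ample bundles. So their orders along the real curves are exactly the
prescribed ones, and each $E_j$ is mapped birationally to a curve in the
blow-up of $I$.

Every exceptional curve above a non-real point is non-real. Hence, by
\ref{rees}, $I\cO_X$ and $I_j\cO_X$ are invertible near every non-real point,
and they have degree zero on the components of $N$. Let $P$ be a connected
component of $N_\C$, or a non-real point of $E_\C\setminus N_\C$. Each of the
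two ideals is generated near $P$ by a single element of $A_\C$. The quotient of
these elements is a function
\begin{equation}\label{t}
t=g'/g,\qquad g,g'\in A_\C,
\end{equation}
whose divisor near $P$ is $E_j$ plus a cycle supported in $N_\C$. Here $g$ has
no zeros outside $E_\C$ near $P$.

Let $Y^\nu$ be the normalized blow-up of $I$. Its exceptional curves are real,
by \ref{rees}, and they include all the $E_j$. Consequently
$J=A\cap H^0(Y^\nu,I^n\cO)$ is convex. Let $Y$ be the blow-up of $J$, with
normalization map $\nu:Y^\nu\to Y$. The ideal $J$ contains the sections of
$I^n\cO(-\Delta)$. For $n\gg 0$ these separate points and tangent vectors
outside $\Delta$, and their common zero set is $\Delta$. So $\nu$ is an
isomorphism above $Y\setminus\nu(\Delta)$. The sheaf
$\cQ=\nu_*\cO_{Y^\nu}/\cO_Y$ is therefore supported on $\nu(\Delta)$, which is
affine. From $H^1(Y,\cO_Y)=0$ we deduce that
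\begin{equation}\label{Q}
H^1(Y^\nu,\cO)=0\qquad\mbox{and}\qquad \tA\to H^0(\cQ)\ \mbox{ is onto.}
\end{equation}
By \ref{tree}, each $E_j$ is mapped isomorphically onto its image in $Y$.

\vspace{1mm}
\noindent (II). {\em The factors of $\tA$ are rational and split.} Let $P$ be a
connected component of $N_\C$. It meets some $E_j$. The map from $X_\C$ to
$Y_\C$ is regular near $P$ and sends $P$ to a point $y$. So $E_j$ meets $P$ in
a single point $x$, and some $c\in\cO_{Y_\C,y}$ restricts to a uniformizer of
$E_j$ at $x$.

Let $B$ be the complete normal ring obtained by contracting $P$. It contains
$c$ and the function $t$ of \eqref{t}. The divisor of $t$ on $\Spec B$ is the
reduced image of $E_j$. So $B/tB$ is a subring of the completed local ring
$\C[[c]]$ of $E_j$ at $x$, and it contains $c$. Hence $B/tB=\C[[c]]$, and $B$
is regular.

Contracting $N$ thus gives a resolution $X_0$ all of whose exceptional curves
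are real. They all appear on $Y^\nu$, so $Y^\nu$ dominates $X_0$. By the Leray
sequence and \eqref{Q}, $H^1(X_0,\cO)=0$.

\vspace{1mm}
\noindent (III). {\em The components of $\Delta$ are real.} By (II) we may take
$X$ split. After blowing up real points, the non-real components of $\Delta$
meet $E$ in non-real points. Assume that such a component exists, and let
$\Gamma$ be one of its complex branches. It meets $E_\C$ at a non-real point
$x\in E_j$. Near $x$ we identify $X_\C$ with $Y^\nu_\C$.

The point $y=\nu(x)$ is non-real. All the components of the closed fibre of
$Y_\C$ are invariant. If two of them contained $y$, they would also contain
$\bar y$, contrary to \ref{tree}. Hence $\nu^{-1}(y)=\{x\}$, and $\cO_{X_\C,x}$
is finite over $\cO_{Y_\C,y}$. Its maximal ideal is generated by $t$ and by an
element $c\in\cO_{Y_\C,y}$, chosen as in (II). By Nakayama's lemma
$\cO_{X_\C,x}=\cO_{Y_\C,y}[t]$.

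Let $\fp\subset A_\C$ be the prime ideal of the image of $\Gamma$. The ring
$(A_\C)_\fp$ is a localization of $\cO_{Y_\C,y}$, and it contains $t$ by
\eqref{t}. So it is a localization of $\cO_{X_\C,x}$, hence regular. This
contradicts $\fc\subset\fp$.

\vspace{1mm}
\noindent (IV). {\em The gluing condition.} Let $\Delta_Y$ be the
scheme-theoretic image of $\Delta\subset Y^\nu$ in $Y$. Its coordinate ring
lies in $R^\nu$. The sheaf $\nu_*\cO_\Delta/\cO_{\Delta_Y}$ is a quotient of
$\cQ$, so \eqref{Q} gives $H^0(\cO_\Delta)\subset S+R^\nu$. For split $X$ the
same inclusion holds for $\Delta\subset X$, since $Y^\nu$ dominates $X$.

By (III) the closed points of $\Delta$ remain real under blow-ups. So we can
choose a split $X$ on which, locally, $\Delta=\{u^m=0\}$ and $E=\{s=0\}$ in
coordinates $(u,s)$. Blowing up $n$ more times replaces $u$ by $u/s^n$. The
union of the resulting rings $H^0(\cO_\Delta)$ is $S^\nu$. Therefore
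$S^\nu=S+R^\nu$.

It remains to see that $S$ is reduced. The nilradical of $K_S$ is a
$K_R$-module contained in $S^\nu$. Its image in $K_S/K_R$ lies in the image of
$S$, which is a finite $R$-module. By Nakayama's lemma this image is zero. So
for every minimal prime $\fp$ of $\fc$ in $A$, the radical of $\fc\tA_\fp$ is
an ideal of $\tA_\fp$ contained in $A_\fp$. By the definition of the conductor
it equals $\fc\tA_\fp$. Hence $S$ is reduced.
\end{proof}

The next statement extends Fernando's theorem on complete intersections
\cite{F3}.

\subsection{Corollary.}\label{gor}
{\em A real Gorenstein singularity with $p(A)=2$ has embedding dimension at
most $3$.}

\begin{proof}
The ideal $\m$ is convex, so $\m^2=(a,b)\m$ by \ref{stable}. Thus $A/(a,b)$ is
an artinian Gorenstein ring whose maximal ideal has square zero. Its length is
at most $2$.
\end{proof}

Combining \ref{main} with \ref{bound}(b) we get:

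\subsection{Corollary.}\label{three}
{\em A split normal singularity with $p_g=1$ has Pythagoras number $3$.}

\subsection{Examples.}\label{ex} \

(a) Every normal toric singularity (for the split torus) is rational and split.
So it has Pythagoras number $2$.

(b) For the Whitney umbrella $z^2=x^2y$ one has $S=S^\nu=\R[[t]]$, and $p=2$.
For $xyz=0$ the curve $\Spec S$ consists of three nodes. The image of $R^\nu$
in $S^\nu/S=\R^3$ has dimension two, hence $p>2$. This agrees with \cite{F3}.

(c) The singularity $x^2+y^3+z^7=0$ has $p_g=1$. Its minimal good resolution
consists of a rational $(-1)$-curve meeting three rational curves with
self-intersections $-2,-3,-7$. The graph has no symmetry, so the resolution is
split, and $p=3$.

(d) The Cohen--Macaulay assumption in \ref{main} cannot be omitted. Let
$A=\R+(x,y)^2\subset\R[[x,y]]$. A sum of squares of non-units of $A$ has order
$\geq 4$. So it is a sum of two squares of series of order $\geq 2$, and
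$p(A)=2$. But the psd element $x^2$ is not a sum of squares in $A$.

(e) On a normal complete intersection of $n-2$ cubic cones in $\R^n$ the
function $\sum x_i^2$ needs $n$ squares. Hence \ref{bound}(a) cannot be
replaced by an absolute bound. We do not know the optimal order of growth in
$p_g$.

\section{The case of rational singularities}

\subsection{Theorem.}\label{rat}
{\em Let $A$ be a real rational singularity. Then $p(A)=2$ if $A$ is split, and
$p(A)=4$ otherwise.}

\begin{proof}
By \ref{bound} we only have to find, for non-split $A$, a sum of squares which
is not a sum of three squares.

\vspace{1mm}
\noindent (I). {\em The resolution.} Take the minimal resolution. If
conjugation reverses an edge of its complex dual graph, blow up the
corresponding node. We get a good resolution $X$. The invariant components of
$E_\C$ form a subtree, and they are real: if there are several, each contains a
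real node, and if there is only one, we use \ref{realdiv}. The union $N$ of the
other components is non-empty, and these have self-intersection $\leq -2$.

Let $W>0$ be a cycle supported on $N$, and let $E'$ be any component of $E_\C$.
Since $\chi(W+E')\geq 1$ and $K\cdot W\geq 0$, we have
\begin{equation}\label{ineq}
W\cdot E'\leq\chi(W)\leq -W^2/2 .
\end{equation}
Fix a connected component $P$ of $N$. It is disjoint from $\bar P$. It meets
the real curves in a single point $E_0\cap E_1$, where $E_0$ is real and
$E_1\subset P$. Let $Z$ be the fundamental cycle of $P$. By \eqref{ineq},
$Z\cdot E_0\leq 1$, so $E_1$ has multiplicity one in $Z$. Set $T=4Z$.

\vspace{1mm}
\noindent (II). {\em A line bundle.} Choose an invariant cycle $Z'>0$ which has
degree zero on the components of $N$ and negative degree on the real ones. Put
$\cL=\cO_X(E_0-mZ')\subset\cO_X$, with $m$ so large that $\cL$, $\cL^2(-Z)$ and
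$\cL(-T-\bar T)$ are nef. The degree of $\cL$ is $1$ on $E_1$ and $0$ on the
other components of $P$.

We claim that {\em if $h_j\in A$ and $\sum h_j^2\in H^0(\cL^2)$, then
$h_j\in H^0(\cL)$}. By \eqref{val}, $h_j$ is a section of $\cL(W)$ for some
$W\geq 0$ supported on $N$. Take $W$ minimal. Then the section does not vanish
on any component of $W$, so $(E_0+W)\cdot W\geq 0$. By \eqref{ineq} this forces
$W=0$.

\vspace{1mm}
\noindent (III). {\em There is $\varphi\in H^0(T,\cL^2)$ which is not a sum of
three squares of elements of $H^0(T,\cL)$.} We look for $\varphi$ among the
sections vanishing on $Z$. Such a section has a leading term
$\varphi_0\in H^0(P,\cL^2(-Z))$.

Suppose that it is a sum of three squares. Restricting to $E_1$ we get three
linear forms whose squares add up to zero. An isotropic subspace of $\C^3$ has
dimension $\leq 1$. So after a linear substitution
$$\varphi=u_1u_2+u_3^2,$$
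where $u_2$ and $u_3$ vanish on $E_1$. The map $H^0(Z,\cL)\to H^0(E_1,\cL)$ is
onto, since $\cL$ is globally generated, and both spaces have dimension $2$ by
\ref{lip}. Hence $u_2$ and $u_3$ vanish on $Z$. It follows that $\varphi_0$ is
divisible by $u_1|_P$. We now choose $\varphi$ so as to reach a contradiction.

$\bullet$ \ {\em Assume that $P\neq E_1$.} Let $P'$ be a connected component of
$\overline{P\setminus E_1}$, meeting $E_1$ at $y$, and let $W$ be the part of
$Z$ supported on $P'$. By \eqref{ineq}, $Z\cdot W=W^2+W\cdot E_1<0$. So the nef
bundle $\cL^2(-Z)$ has positive degree on $P'$. Since $P$ is a tree of
projective lines, there is a section $\varphi_0$ whose only zero on $E_1$ is
$y$, and which is not identically zero on $P'$. It lifts to $X_\C$, because
$\cL^2(-Z)$ is globally generated and $H^1(\cO(-P))=0$. Let $\varphi$ be the
restriction of a lift to $T$. Then $u_1$ must vanish at $y$. As $\cL$ is
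trivial on $P'$, $u_1$ vanishes on $P'$, and so does $\varphi_0$. This is a
contradiction.

$\bullet$ \ {\em Assume that $P=E_1$.} Choose $a,b\in H^0(T,\cL)$ which give a
basis on $E_1$, and let $y$ be the zero of $a|_{E_1}$. Choose functions
$s,t\in H^0(\cO_T)$ vanishing on $E_1$, such that the leading term of $s$
vanishes only at $y$ and the leading term of $t$ does not vanish at $y$. These
choices are possible since all the bundles $\cO_{E_1}(-nE_1)$, $n\geq 0$, have
non-negative degree. Put
$$\varphi=sa^2+t^3b^2.$$
Again $\varphi_0$ vanishes only at $y$, so $u_1|_{E_1}$ is a nonzero multiple
of $a|_{E_1}$. The zero scheme of $u_1$ in $T$ is $\Spec\C[t]/(t^4)$. On it
$a/b\in(t)$ and $s\in(t^2)$, hence $(u_3/b)^2=t^3$. This is impossible.

\vspace{1mm}
\noindent (IV). {\em Conclusion.} Since $H^1(\cO_T)=0$, the sequence
\eqref{kosz} on $T$ shows that $H^0(T,\cL^2)$ is spanned by products. So
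$\varphi=\sum w_l^2$ for some $w_l\in H^0(T,\cL)$. The bundle $\cL(-T-\bar T)$
is nef, so the map
$$H^0(X_\C,\cL)\to H^0(T,\cL)\oplus H^0(\bar T,\cL)$$
is onto. Let $g_l\in H^0(X,\cL)$ be the real part of a preimage of
$(w_l,\bar w_l)$. Then $f=\sum g_l^2$ restricts to $\varphi$ on $T$. By (II)
and (III), $f$ is not a sum of three squares in $A$.
\end{proof}

\subsection{Example.}\label{exrat}
Consider two real forms of the $A_{n-1}$ singularity, $n\geq 3$. The germ
$x^2-y^2=z^n$ is split and has Pythagoras number $2$, in agreement with
\cite{F2}. For $x^2+y^2=z^n$ conjugation reverses the chain of exceptional
curves, and the Pythagoras number is $4$.

\end{document}
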